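\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\oN}{\overline{N}}
\newcommand{\oB}{\overline{B}}
\newcommand{\Had}{H_{\rm ad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Transversal slices and Engel words]{Transversal slices to conjugacy classes\\ and the surjectivity of Engel word maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Engel word is surjective on every semisimple algebraic
group over an algebraically closed field, and on every finite simple group of
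Lie type over a field whose order is large in terms of the word and the rank.
The word map is degenerated to the embedding of a slice which meets each
non--central conjugacy class transversally. The method applies to all words
satisfying a simple combinatorial condition. In particular, almost every word
in three or more letters is surjective on all adjoint semisimple groups over
algebraically closed fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_d$ be the free group on $x_1,\ldots,x_d$, and let $w\in F_d$. For any
group $G$ substitution defines the word map $w:G^d\rightarrow G$. We denote its
image by $w(G)$ and say that $w$ is surjective on $G$ if $w(G)=G$.

Suppose that $G$ is a connected semisimple algebraic group over an
algebraically closed field. By a theorem of Borel \cite{Bo} the word map is
dominant for every $w\neq 1$. It need not be surjective, even for adjoint $G$,
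as power maps show (see \cite{St2}). On the other hand, the commutator
$[x,y]=xyx^{-1}y^{-1}$ is always surjective \cite{Re}. The problem of
deciding which words are surjective is discussed in the surveys
\cite{KKP,GKP}. On $PSL_2(\mathbb{C})$ surjectivity was proved in \cite{BZ}
for all words outside the second derived subgroup of $F_d$. Much less is known
in higher rank.

The standard test case is the sequence of Engel words,
\begin{equation}\label{engel}
e_0=x,\qquad e_m=[e_{m-1},y],\quad m\geq 1.
\end{equation}
They are surjective on $SU(n)$ (see \cite{ET}). For simple algebraic groups
they were studied by Gordeev \cite{Go}, whose results concern semisimple
elements, unipotent elements and groups of small rank. The difficulty lies in
the elements whose semisimple and unipotent parts are both nontrivial. To our
knowledge the surjectivity of $e_m$, $m\geq 2$, on an arbitrary simple
algebraic group has remained open.

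There is a parallel question for finite groups. Shalev conjectured that Engel
words are surjective on all finite non--abelian simple groups (see
\cite{Sh,BGG}). For $m=1$ this is the Ore conjecture, proved in \cite{LOST}.
For general $m$, Bandman, Garion and Grunewald \cite{BGG} proved surjectivity
on $PSL_2(q)$ for $q\geq q_0(m)$. The recent paper \cite{RS} treats $SL_2$ over
local rings. We know of no corresponding result for all $m$ and all Lie types.

Our approach is related to the theory of transversal slices to conjugacy classes.
Let $H$ be a maximal torus of $G$, and let $N$ and $\oN$ be the unipotent
radicals of two opposite Borel subgroups containing $H$. Steinberg \cite{St1}
found a cross--section for the regular classes inside the Bruhat cell of a
Coxeter element. Sevostyanov \cite{Se} extended this construction to every
conjugacy class in the Weyl group. He puts the elements of a cell into normal
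form by conjugating them with a unipotent group. He then proves transversality
by treating the directions of the two opposite unipotent groups and those of
the torus separately. The torus directions are supplied by the action of the
Weyl group element.

In this paper we use transversality to solve word equations. The slice that we
need is $\oN N$. It contains the two unipotent directions from the start, and
only the torus directions are missing. In Proposition \ref{slice} we obtain them
by conjugating with $N$ inside a Bruhat cell whose Weyl group element involves
all simple reflections. It follows that $\oN N$ meets every non--central class
transversally at some point. This refines the Gauss decomposition theorem of
Ellers and Gordeev \cite{EG1,EG2,CEG}.

The point of transversality is that it survives deformation. We substitute into
$w$ small unipotent perturbations of torus elements, and let the torus elements
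go to infinity. For a large class of words, which we call extremal, all but two
of the perturbations disappear in the limit, and the word map degenerates to the
embedding $\oN N\hookrightarrow G$. Since the limit meets a given class
transversally, the nearby maps meet it too.

In Section \ref{sec2} we deduce that every non--central element of a split
simply connected simple group $G$ over a field $k$ is a value of every extremal
word (Proposition \ref{main}). Here $k$ can be algebraically closed, local, or
finite of sufficiently large order.

In Section \ref{sec3} we turn to Engel words. We show that \emph{$e_m$ is
surjective on every connected semisimple group over an algebraically closed
field of any characteristic} (Proposition \ref{engelalg}). We also show that
\emph{$e_m$ is surjective on every finite simple group of Lie type of rank $r$
over $\mathbb{F}_q$, twisted or not, as soon as $q\geq q_0(m,r)$}
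(Proposition \ref{engelfin}). This proves Shalev's conjecture for all but
finitely many groups of Lie type of any given rank. We do not treat alternating
groups, or fields which are small relative to the rank.

Finally, in Section \ref{sec4} we show that for $d\geq 3$ the proportion of
extremal words among reduced words of length $n$ tends to $1$. Thus for almost
all words dominance in Borel's theorem can be replaced by surjectivity, on all
adjoint groups at once. The question for an arbitrary word is not decided here.

\section{Transversal slices and degenerations of word maps}\label{sec2}

In this section we show that $\oN N$ is transversal to the non--central
conjugacy classes, and then deform it into the image of a word map. We first fix
the notation.

Let $k$ be a field and $G$ a split simply connected simple algebraic group over
$k$ of rank $r$. Let $H$ be a split maximal torus, $B=HN$ and $\oB=H\oN$
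opposite Borel subgroups, $\alpha_1,\ldots,\alpha_r$ the simple roots, and
$s_1,\ldots,s_r$ the simple reflections in the Weyl group $W$. For each $i$ fix a
homomorphism $SL_2\rightarrow G$ associated to $\alpha_i$. Denote by
$X_i(\tau)$, $Y_i(\tau)$, $\alpha_i^\vee(\tau)$ and $\dot s_i$ the images of
$$
\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\\tau&1\end{pmatrix},\quad
\begin{pmatrix}\tau&0\\0&\tau^{-1}\end{pmatrix},\quad
\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
For $s\in W$ let $\dot s$ be the product of the $\dot s_i$ along a reduced
decomposition of $s$, and put $N_s=N\cap \dot s\oN\dot s^{-1}$. Recall that
multiplication is an open immersion
\begin{equation}\label{gauss}
\oN\times H\times N\rightarrow G,
\end{equation}
and that the map
\begin{equation}\label{bruhat}
N_s\times H\times N\rightarrow B\dot sB,\qquad (n_1,h,n_2)\mapsto n_1\dot shn_2,
\end{equation}
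is an isomorphism of varieties. The support of $s$ is the set of indexes $i$ such
that $s_i$ occurs in a reduced decomposition of $s$.

\begin{lemma}\label{support}
Every non--central element $g\in G(k)$ is conjugate under $G(k)$ to an element
of a cell $B\dot sB$, where $s$ has support $\{1,\ldots,r\}$.
\end{lemma}

\begin{proof}
Replace $g$ by a conjugate lying in a cell $B\dot sB$ for which the support $J$
of $s$ is as large as possible.

Suppose that $J$ is empty. Then all conjugates of $g$ lie in $B$, and hence
$g\in B\cap\oB=H$. Since $g$ is not central, $\alpha_i(g)\neq 1$ for some $i$.
But then $Y_i(1)gY_i(1)^{-1}=Y_i(1-\alpha_i(g)^{-1})g\notin B$, a contradiction.

Suppose that $J$ is a nonempty proper subset. Choose $i\notin J$ joined to a
vertex of $J$ in the Dynkin diagram. The orthogonal projection of $-\alpha_i$ to
the span of the $\alpha_j$, $j\in J$, is nonzero and dominant for the subgroup
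$W_J$ generated by the $s_j$, $j\in J$. Its stabilizer in $W_J$ is a proper
standard parabolic subgroup, which cannot contain $s$. Therefore
$s^{-1}\alpha_i\neq\alpha_i$. The roots $s^{\pm1}\alpha_i$ are positive, so
$l(s_iss_i)=l(s)+2$. Hence $\dot s_ig\dot s_i^{-1}$ lies in the cell of
$s_iss_i$, whose support is $J\cup\{i\}$. This contradicts the choice of $J$.
\end{proof}

\begin{proposition}\label{slice}
Let $g\in G(k)$ be non--central. There is a morphism $c:H\rightarrow G$, defined
over $k$, such that
\begin{equation}\label{gamma}
\gamma(h):=c(h)gc(h)^{-1}\in\oN hN\quad\hbox{for all }h\in H.
\end{equation}
In particular, $\oN N$ is transversal to the conjugacy class of $g$ at the point
$\gamma(1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{support} and (\ref{bruhat}), after a conjugation we may assume
that
$$
g=\dot sh_0n_0,\qquad h_0\in H(k),\quad n_0\in N(k),
$$
where $s$ has full support. Let $s=s_{j_1}\cdots s_{j_l}$ be a reduced
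decomposition. For $\tau=(\tau_1,\ldots,\tau_l)\in\Gm^l$ put
$$
Y(\tau)=Y_{j_1}(\tau_1)\cdots Y_{j_l}(\tau_l)\in\oN.
$$
A computation in $SL_2$ gives
$Y_j(\tau)=X_j(\tau^{-1})\dot s_j\alpha_j^\vee(\tau)X_j(\tau^{-1})$ for
$\tau\in\Gm$. If $n$ and $n'$ represent elements of $W$ whose lengths add, then
$NnN\cdot Nn'N=Nnn'N$. Therefore
\begin{equation}\label{Ytau}
Y(\tau)=n_1(\tau)\,\dot s\,\theta(\tau)\,n_2(\tau),\qquad
\theta(\tau)=\prod_{i=1}^l\beta_i^\vee(\tau_i),
\end{equation}
where $\beta_i^\vee=s_{j_l}\cdots s_{j_{i+1}}\alpha_{j_i}^\vee$. By
(\ref{bruhat}) we can take for $n_1$ and $n_2$ morphisms from $\Gm^l$ to $N_s$
and to $N$.

For $1\leq j\leq r$ let $i(j)$ be the last position at which $s_j$ occurs in the
decomposition. Then $\beta_{i(j)}^\vee-\alpha_j^\vee$ is an integral combination
of the coroots $\alpha_{j'}^\vee$ with $i(j')>i(j)$. So the $\beta_{i(j)}^\vee$
form a basis of the coroot lattice. As $G$ is simply connected, $\theta$ restricts
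to an isomorphism onto $H$ from the subtorus on which all the other coordinates
$\tau_i$ equal $1$. Thus there is a morphism $h\mapsto\tau(h)$ with
$\theta(\tau(h))=h_0h^{-1}$.

Put $\tau=\tau(h)$ and $c(h)=n_1(\tau)$. By (\ref{Ytau}),
$$
c(h)\dot sh_0=Y(\tau)n_2(\tau)^{-1}h\in\oN hN.
$$
Multiplying on the right by $n_0c(h)^{-1}\in N$ we obtain (\ref{gamma}).

In the coordinates (\ref{gauss}) the variety $\oN N$ is the fiber over $1$ of the
projection to $H$, and $\gamma$ is a section of this projection. Hence the image
of $d\gamma$ at $1$ is complementary to the tangent space of $\oN N$. Since
$\gamma$ factors through the orbit map of $g$, this proves transversality.
\end{proof}

\begin{remark}
For each fixed $h\in H(k)$ the existence of a conjugate of $g$ in $\oN hN$ is due
to Ellers and Gordeev, and the proof in \cite{CEG} also uses Bruhat cells. What
we need in addition is the regular dependence on $h$. The parametrization
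$Y(\tau)$ is the one used in \cite{Lu}.
\end{remark}

Next we describe the words to which the method applies. Write
\begin{equation}\label{word}
w=x_{i_1}^{\delta_1}\cdots x_{i_n}^{\delta_n},\qquad\delta_j=\pm1,
\end{equation}
where the expression is not required to be reduced. We call the $j$th factor an
occurrence of $x_{i_j}$. Its \emph{position} $p_j\in\Z^d=F_d/[F_d,F_d]$ is the
image of the product of the first $j-1$ factors if $\delta_j=1$, and of the first
$j$ factors if $\delta_j=-1$. Its \emph{height} with respect to a homomorphism
$\varphi:F_d\rightarrow\R$ is $\varphi(p_j)$.

\begin{definition}
A word $w$ is called extremal if there are an expression (\ref{word}), a
homomorphism $\varphi:F_d\rightarrow\Z$ with $\varphi(w)=0$, and generators
$a,b\in\{x_1,\ldots,x_d\}$, possibly equal, such that $a$ has a unique highest
occurrence and $b$ has a unique lowest occurrence.
\end{definition}

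The condition consists of finitely many strict inequalities on the rational
subspace $\varphi(w)=0$. So one obtains the same words if $\varphi$ is allowed
to take real values. A condition of this kind appears in Brown's criterion
\cite{Br} for a one--relator group on two generators to have a homomorphism onto
$\Z$ with finitely generated kernel.

Let $\Had$ be the image of $H$ in the adjoint group. The characters
$\eps_i=\alpha_i^{-1}$ identify $\Had$ with $\Gm^r\subset\A^r$. Let $\nu$ be the
index of the root lattice in the weight lattice. The $\nu$th power map of $H$
factors through a homomorphism
$$
t:\Had\rightarrow H,\qquad \alpha_i(t(\eps))=\eps_i^{-\nu}.
$$
We write $t$ for $t(\eps)$, and put
\begin{equation}\label{kappa}
\kappa(\eps,u)=t^{-1}ut,\quad u\in N,\qquad
\overline\kappa(\eps,v)=tvt^{-1},\quad v\in\oN.
\end{equation}
These maps multiply each root coordinate by a nonconstant monomial in the
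$\eps_i$. Hence they extend to morphisms $\A^r\times N\rightarrow N$ and
$\A^r\times\oN\rightarrow\oN$, which are identically equal to $1$ at $\eps=0$.

\begin{lemma}\label{degen}
Let $w$ be extremal with respect to $\varphi,a,b$. There is a morphism
$$
\Phi:\A^r\times\oN\times N\rightarrow G
$$
with the following properties.

\begin{enumerate}
\item For $\eps\in\Had$ one has
$\Phi(\eps,v,u)=w(\xi_1t^{\varphi(x_1)},\ldots,\xi_dt^{\varphi(x_d)})$, where the
$\xi_i$ are fixed words in $t,v,u$, and $\xi_i=1$ if $x_i\neq a,b$.

\item $\Phi(0,v,u)=vu$ if the lowest occurrence of $b$ precedes the highest
occurrence of $a$ or coincides with it. Otherwise $\Phi(0,v,u)=uv$.
\end{enumerate}
\end{lemma}

\begin{proof}
For arbitrary $\xi_i\in G$, moving the powers of $t$ to the right and using
$\varphi(w)=0$, we get
\begin{equation}\label{expand}
w(\xi_1t^{\varphi(x_1)},\ldots,\xi_dt^{\varphi(x_d)})
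=\prod_{j=1}^n t^{\varphi(p_j)}\,\xi_{i_j}^{\delta_j}\,t^{-\varphi(p_j)}.
\end{equation}
Let $M_+$ and $\delta_+$ be the height and the exponent of the highest
occurrence of $a$. Let $M_-$ and $\delta_-$ be those of the lowest occurrence of
$b$. Put
$$
\xi_+=t^{-M_+}u^{\delta_+}t^{M_+},\qquad \xi_-=t^{-M_-}v^{\delta_-}t^{M_-}.
$$
If $a\neq b$, assign $\xi_+$ to $a$ and $\xi_-$ to $b$. If $a=b$, assign to this
generator $\xi_-\xi_+$ when $\delta_+=1$, and $\xi_+\xi_-$ when $\delta_+=-1$.
Assign $1$ to the other generators.

The right hand side of (\ref{expand}) is now a product of factors
$t^{-i}u^{\pm1}t^{i}$ and $t^{i}v^{\pm1}t^{-i}$ with $i\geq0$. By (\ref{kappa})
each of them extends to $\eps\in\A^r$, and equals $1$ at $\eps=0$ when $i>0$. By
extremality exactly two factors have $i=0$. They are $u$ and $v$, and they appear
in the order stated in (2).
\end{proof}

To pass from varieties to rational points we use two known facts. A field $k$ is
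called large if every curve over $k$ with a smooth $k$--point has infinitely many
$k$--points. Algebraically closed fields, $\R$, and fields complete with respect
to a nontrivial valuation are large (see \cite{Po}). For finite fields we use
the Lang--Weil estimate \cite{LW} in the following form.

\medskip
(LW) \emph{A geometrically irreducible affine variety over $\mathbb{F}_q$ has an
$\mathbb{F}_q$--point if $q$ exceeds a constant depending only on its degree and
on the dimension of the ambient affine space.}
\medskip

We come to the principal result of this section.

\begin{proposition}\label{main}
Let $w$ be an extremal word and $G$ a split simply connected simple group of rank
$r$ over $k$. Assume that $k$ is large, or that $k$ is finite of order at least a
constant $q_0(w,r)$. Then $w(G(k))$ contains every non--central element of
$G(k)$.

In particular, $w$ is surjective on the quotient of $G(k)$ by its center, and on
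every adjoint semisimple group over an algebraically closed field.
\end{proposition}

\begin{proof}
Replacing $\varphi$ by $-\varphi$ and interchanging $a$ and $b$ if necessary, we
may assume that $\Phi(0,v,u)=vu$. Restrict $\Phi$ to the line
$\eps_1=\cdots=\eps_r$, and denote the coordinate on this line by $\eps$.

Let $g\in G(k)$ be non--central, and let $\gamma$ be as in Proposition
\ref{slice}. Write $\gamma(h)=\gamma_-(h)h\gamma_+(h)$ according to
(\ref{gauss}). Consider the closed subscheme
$\mathcal{Y}\subset\A^1\times\oN\times N\times H$ given by the equation
\begin{equation}\label{maineq}
\Phi(\eps,v,u)=\gamma(h).
\end{equation}
It contains the $k$--point $P=(0,\gamma_-(1),\gamma_+(1),1)$. Near $P$ both sides
of (\ref{maineq}) lie in the image of (\ref{gauss}). In these coordinates, and at
$\eps=0$, the equation reads
$$
v=\gamma_-(h),\qquad 1=h,\qquad u=\gamma_+(h).
$$
The Jacobian of this system with respect to $(v,u,h)$ is invertible. Therefore
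$\mathcal{Y}\rightarrow\A^1$ is \'etale at $P$.

It follows that $P$ lies on a unique irreducible component $\mathcal{Y}_0$ of
$\mathcal{Y}$. This component is a curve on which $\eps$ is nonconstant. It is
smooth at the rational point $P$, and hence geometrically irreducible.

If $k$ is large, $\mathcal{Y}_0$ has a $k$--point with $\eps\neq0$. Suppose that
$k$ is finite. Only finitely many root systems and reduced decompositions can
occur for given $r$, and $g$ enters (\ref{maineq}) only through the coefficients.
So $\mathcal{Y}$ is defined by a bounded number of equations of bounded degree,
with bounds depending only on $w$ and $r$. By B\'ezout's theorem the affine curve
$\mathcal{Y}_0\cap\{\eps\neq0\}$ has bounded degree, and by (LW) it has a
$k$--point if $|k|\geq q_0(w,r)$.

At such a point Lemma \ref{degen}(1) shows that $c(h)gc(h)^{-1}\in w(G(k))$, where
$c(h)\in G(k)$. The set $w(G(k))$ is invariant under conjugation, so it contains
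$g$.

The last assertions follow because $1$ is always a value of $w$, and because an
adjoint group over an algebraically closed field is a product of central
quotients of simply connected simple groups.
\end{proof}

\begin{remark}
The generic fiber of an extremal word map $G^d\rightarrow G$ is geometrically
irreducible. Indeed, let $K=k(G)$ and let $g\in G(K)$ be the generic point. By
Proposition \ref{main} the fiber over $g$ has a point over the large field
$K((z))$. This fiber is normal and irreducible, so the algebraic closure of $K$
in its function field consists of regular functions. Evaluation at the point
embeds that closure in $K((z))$, and hence it equals $K$. The same property was
studied for random words in \cite{La}, where its consequences for
equidistribution over finite fields are explained.
\end{remark}

\section{Engel words}\label{sec3}

We now apply the results of Section \ref{sec2} to the words (\ref{engel}).

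\begin{lemma}\label{engelext}
For every $m\geq0$ the word $e_m$ is extremal with respect to $a=b=x$ and the
homomorphism given by $\varphi(x)=0$, $\varphi(y)=1$.
\end{lemma}

\begin{proof}
Expand $e_m=e_{m-1}ye_{m-1}^{-1}y^{-1}$ without cancelling, and note that
$\varphi(e_{m-1})=0$. The occurrences of $x$ in the first copy of $e_{m-1}$ keep
their heights, and those in the second copy are raised by $1$. By induction $x$
has $\binom{m}{j}$ occurrences of height $j$. In particular it has exactly one
occurrence at each of the extreme heights $0$ and $m$.
\end{proof}

\begin{proposition}\label{engelalg}
Let $G$ be a connected semisimple algebraic group over an algebraically closed
field. Then $e_m$ is surjective on $G$ for every $m\geq1$.
\end{proposition}

\begin{proof}
Surjectivity passes to products and quotients, so we may assume that $G$ is
simple and simply connected. Non--central elements are values of $e_m$ by Lemma
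\ref{engelext} and Proposition \ref{main}.

For central elements we use Got\^o's argument, as in \cite{ET,Go}. Let $s$ be a
Coxeter element. The endomorphism $h\mapsto[h,\dot s]=h\cdot s(h)^{-1}$ of $H$ is
surjective, because $s$ fixes no nonzero cocharacter. Its $m$th iterate is
$h\mapsto e_m(h,\dot s)$. Thus $e_m(G)$ contains $H$, and hence the center.
\end{proof}

Proposition \ref{main} also shows that Engel words are surjective on
$PSL_n(\R)$, on $PSL_n(\mathbb{Q}_p)$, and on the untwisted finite simple groups
of Lie type over sufficiently large fields. To include the twisted groups we
modify the argument. The outer commutator in $e_m$ allows us to absorb the torus
directions into the centralizer of $y$.

Let $G$ be a simply connected simple group over $\Fp$, and let $F$ be a Steinberg
endomorphism which preserves $H$, $N$ and $\oN$. Apart from finitely many
exceptions, the finite simple groups of Lie type are the quotients of the groups
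$G^F$ by their centers. We denote by $q$ the order of the field of definition.
We need two further results. The first is the theorem of Ellers and Gordeev in
the twisted case \cite{EG1,EG2,CEG}.

\medskip
(EG) \emph{If $G^F$ is quasisimple, then every non--central element of $G^F$ is
conjugate in $G^F$ to a product $g_-g_+$ with $g_-\in\oN^F$ and $g_+\in N^F$.}
\medskip

The second replaces (LW), and is used only for the Suzuki and Ree groups. It is
the special case of Hrushovski's twisted Lang--Weil estimate
\cite[Theorem 1.1]{Hr} in which the correspondence is a graph (see also
\cite{SV}).

\medskip
(H) \emph{Let $X$ be an irreducible affine variety over $\Fp$, $Q$ a power of
$p$, and ${\rm Fr}_Q$ the map raising all coordinates to the power $Q$. Let
$\sigma:X\rightarrow{\rm Fr}_Q(X)$ be a bijective morphism. Then
$\sigma(z)={\rm Fr}_Q(z)$ for some $z\in X$, provided that $Q$ exceeds a constant
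depending only on the ambient dimension and on the degrees of $X$ and of the graph
of $\sigma$.}

\begin{proposition}\label{engelfin}
For all $m,r\geq1$ there is a constant $q_0(m,r)$ such that $e_m$ is surjective on
every finite simple group of Lie type of rank $r$ over a field of order
$q\geq q_0(m,r)$.
\end{proposition}

\begin{proof}
It makes no difference whether we bound the rank of the finite group or that of
$G$, so let $r$ be the rank of $G$. For large $q$ the group $G^F$ is quasisimple.
By (EG) it suffices to show that $g=g_-g_+$ belongs to $e_m(G^F)$ whenever
$g_-\in\oN^F$ and $g_+\in N^F$.

Let $\Phi$ be the morphism of Lemma \ref{degen} for the word $e_{m-1}$, with
$\varphi,a,b$ as in Lemma \ref{engelext}. The lowest occurrence of $x$ is the
first letter, so $\Phi(0,v,u)=vu$. For $\eps\in\Had$ we have
$\Phi(\eps,v,u)=e_{m-1}(\xi,t)$, where $\xi$ is a word in $t,v,u$.

Let $\mathcal{Y}$ be the closed subscheme of
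$$
\mathcal{X}=\A^r\times\oN\times N\times\oN\times N\times H
$$
consisting of the points $(\eps,v',u',v,u,h)$ such that
\begin{equation}\label{system}
v'\,\overline\kappa(\eps,v')^{-1}=g_-,\qquad
u'\,\kappa(\eps,u')^{-1}=g_+,\qquad
\kappa(\eps,u')\,\Phi(\eps,v,u)\,h=v'.
\end{equation}

First we show that an $F$--fixed solution with $\eps\in\Had$ is enough. Put
$n=\kappa(\eps,u')=t^{-1}u't$. The first two equations give
$$
g=v'tv'^{-1}t^{-1}\cdot tnt^{-1}n^{-1},
$$
and therefore $n^{-1}gn=[n^{-1}v',t]$. By the third equation
$n^{-1}v'=e_{m-1}(\xi,t)h$. Since $h$ commutes with $t$,
\begin{equation}\label{value}
n^{-1}gn=[e_{m-1}(\xi,t),t]=e_m(\xi,t).
\end{equation}
The homomorphism $t$ commutes with $F$. So if the solution is fixed by $F$, then
$n,\xi,t\in G^F$, and (\ref{value}) shows that $g\in e_m(G^F)$.

Next we find an $F$--stable component of $\mathcal{Y}$. At $\eps=0$ the system
(\ref{system}) becomes
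$$
v'=g_-,\qquad u'=g_+,\qquad vuh=v'.
$$
It has the solution $P=(0,g_-,g_+,g_-,1,1)$. The map $(v,u,h)\mapsto vuh$ is an
open immersion by (\ref{gauss}), so $\mathcal{Y}\rightarrow\A^r$ is \'etale at $P$.
Let $\mathcal{Y}_0$ be the unique irreducible component through $P$, and let $X$
be its open subset where $\eps\in\Had$. Then $X$ is a nonempty irreducible affine
variety of dimension $r$. As in the proof of Proposition \ref{main}, its degree
is bounded in terms of $m$ and $r$.

On $\Had$ the endomorphism $F$ permutes the coordinates $\eps_i$ and raises them
to powers of $p$. It therefore extends to $\A^r$, fixing the origin, and acts on
$\mathcal{X}$ as a homeomorphism. The maps $\kappa$, $\overline\kappa$ and $\Phi$
commute with $F$ over the dense subset $\Had$, and hence everywhere. Since $F$
fixes $g_\pm$, it preserves the set $\mathcal{Y}$ and fixes $P$. By the uniqueness
of $\mathcal{Y}_0$ we conclude that $F(X)=X$.

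It remains to find a fixed point of $F$ on $X$. If $G^F$ is not a Suzuki or Ree
group, $F$ is the Frobenius map of a rational structure which becomes split over
an extension of degree at most $3$. For this structure $X$ is a geometrically
irreducible variety of bounded degree, and (LW) applies. In the remaining cases
$p\in\{2,3\}$, $q=p^{2f+1}$ and $F=\sigma^{2f+1}$, where $\sigma$ is the special
isogeny with $\sigma^2={\rm Fr}_p$. It acts on $\mathcal{X}$ in the same way as
$F$, and $\sigma F={\rm Fr}_Q$ for $Q=p^{f+1}$. Thus $\sigma$ maps $X$ bijectively
onto ${\rm Fr}_Q(X)$, and the condition $F(z)=z$ is equivalent to
$\sigma(z)={\rm Fr}_Q(z)$. As $\sigma$ does not depend on $f$, (H) applies. In
all cases $X^F$ is nonempty for $q\geq q_0(m,r)$.
\end{proof}

\begin{remark}
The proof works for every word $[w,y]$ such that $y$ is a generator and $w$ is
extremal with $\varphi(y)=1$ and $a,b\neq y$. If $\Phi(0,v,u)=uv$, the point $P$
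is the same, and $(v,u,h)\mapsto uvh$ is again an open immersion. Replacing $y$ by
$y^{-1}$, one obtains in particular the Engel words defined with the convention
$[x,y]=x^{-1}y^{-1}xy$.
\end{remark}

\section{Generic words}\label{sec4}

In this section we show that extremality is the typical case. The use of the
convex hull of a Brownian bridge, together with a local modification of the word,
follows Sapir and \v Spakulov\'a \cite{SS}, who studied a one--sided condition of
the same kind. We need the following result of Evans \cite{Ev} (see also
\cite[Section 10.4]{MP}). Almost surely, there is no positive time $\tau$ such that
a planar Brownian path stays, during a two--sided neighborhood of $\tau$, in a cone
of angle less than $\pi$ with vertex at its position at time $\tau$. By local
absolute continuity the same holds for a Brownian bridge at all times in $(0,1)$.

\begin{proposition}\label{generic}
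Let $d\geq3$, and let $\Sigma_n\subset F_d$ be the set of reduced words of length
$n$. The proportion of extremal words in $\Sigma_n$ tends to $1$ as
$n\rightarrow\infty$. Consequently, the proportion of words in $\Sigma_n$ which
are surjective on all adjoint semisimple groups over all algebraically closed
fields tends to $1$.
\end{proposition}

\begin{proof}
Fix $K\geq2$. For each nonzero $\zeta\in\R^d$ choose orthonormal vectors
$f(\zeta),f'(\zeta)$ orthogonal to $\zeta$. We make this choice depend only on the
direction of $\zeta$, and continuously outside a closed null set. Let
$\varphi_i:F_d\rightarrow\R$, $1\leq i\leq K$, be the scalar product with
$$
\cos(\pi i/K)f(\zeta)+\sin(\pi i/K)f'(\zeta).
$$
For each $\zeta$ and $i$ choose a letter $c_i\in\{x_1^{\pm1},\ldots,x_d^{\pm1}\}$
with $\varphi_i(c_i)>0$, and a generator $a_i\neq c_i^{\pm1}$. To a reduced word
$w$ we attach the data defined by its image $\zeta\in\Z^d$, when this image is
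nonzero. Thus $\varphi_i(w)=0$ for all $i$.

Call an occurrence of $a_i$ \emph{$i$--extreme} if its $\varphi_i$--height is
maximal or minimal among the occurrences of $a_i$. Denote these two heights by
$M_i^+$ and $M_i^-$. Call $w$ \emph{$i$--good} if each of them is attained exactly
once. An $i$--good word is extremal. Finally, call $w$ \emph{separated} if
$\zeta\neq0$, all generators occur in $w$, and for all $i\neq j$ every
$i$--extreme occurrence has $\varphi_j$--height in the interval
$(M_j^-+2,M_j^+-2)$.

We first show that a uniformly random $w\in\Sigma_n$ is separated with probability
tending to $1$. Let $S_0,\ldots,S_n\in\Z^d$ be the images of the prefixes of $w$.
The steps form an irreducible aperiodic Markov chain, and the conditional mean of
a step is $1/(2d-1)$ times the previous step. So $S_j$ differs by a bounded amount
from a martingale with bounded nondegenerate increments. By the invariance
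principle, and by symmetry under signed permutations of the coordinates,
$S_{\lfloor n\tau\rfloor}/\sqrt n$ converges in law to a positive multiple of a
standard Brownian motion $\beta_\tau$, $0\leq\tau\leq1$.

The process $\beta_\tau-\tau\beta_1$ is independent of $\beta_1$. Therefore the
projection of $\beta_\tau$ to the plane spanned by $f(\beta_1)$ and $f'(\beta_1)$
is a planar Brownian bridge. Suppose that a point of the bridge were extreme for
both $\varphi_i$ and $\varphi_j$, $i\neq j$. Then the bridge would lie in a cone of
angle less than $\pi$ with vertex at this point. Almost surely this does not
happen at the end points, because each $\varphi_i$ takes both signs on the bridge.
By Evans' theorem it almost surely does not happen at other times either.

With probability tending to $1$, every generator occurs in every subword of $w$ of
length $\lfloor n^{1/4}\rfloor$. In this event $M_i^\pm$ differ by $o(\sqrt n)$
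from the extreme values of $\varphi_i$ on the whole path. By the Skorokhod
representation we may assume that the rescaled paths converge uniformly almost
surely. A failure of separation for infinitely many $n$ would then produce a point
of the bridge which is extreme for two of the $\varphi_i$. This proves the claim.

Now let $\mathcal{B}_n\subset\Sigma_n$ be the set of separated words which are not
$i$--good for any $i$. Let $w\in\mathcal{B}_n$ and $1\leq i\leq K$. Replace the
first highest occurrence $a_i^{\pm1}$ by $c_ia_i^{\pm1}c_i^{-1}$, and the first
lowest occurrence $a_i^{\pm1}$ by $c_i^{-1}a_i^{\pm1}c_i$. Denote by $w^{(i)}$ the
reduced form of the result. It has length at most $n+4$ and the same image
$\zeta$.

The two chosen occurrences now have heights $M_i^\pm\pm\varphi_i(c_i)$, while all
the other letters of $w$ keep their positions. Two letters can cancel only if they
have the same position. So the chosen occurrences do not cancel, and every
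cancellation involves one of the four inserted letters. Hence $w^{(i)}$ is
$i$--good, and $w$ can be recovered from $w^{(i)}$ and $i$ by undoing the two
replacements.

The positions of all letters which were created, moved or cancelled lie within
distance $2$ of the original positions of the chosen occurrences. Since $w$ is
separated, the $j$--extreme occurrences are unchanged for $j\neq i$. Thus
$w^{(i)}$ is not $j$--good for $j\neq i$, and so $w^{(i)}$ determines $i$.

We conclude that $(w,i)\mapsto w^{(i)}$ is injective, and therefore
$$
K|\mathcal{B}_n|\leq\sum_{l\leq n+4}|\Sigma_l|\leq2(2d-1)^4|\Sigma_n|.
$$
The upper limit of the proportion of non--extremal words is thus at most
$2(2d-1)^4/K$. Since $K$ is arbitrary, it is zero. The second assertion follows
from Proposition \ref{main}.
\end{proof}

\end{document}
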